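\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\tall}{{\operatorname{tall}}}
\newcommand{\short}{{\operatorname{short}}}

\begin{document}
\title[Trivial paintings and K\"ahler structures]{Complexity one Hamiltonian $T$-manifolds with trivial paintings are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
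Charton, Kessler, and Tolman proved that a compact, connected complexity one Hamiltonian $T$-manifold with an invariant compatible complex structure has a trivial painting, and they conjectured the converse. We prove the converse in every dimension and genus, without assuming that the manifold is tall. To do so, we also prove a conjecture of Karshon and Tolman: every compact, connected complexity one Hamiltonian $T$-manifold is determined by its genus, Duistermaat-Heckman measure, skeleton, and painting.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $T$ is a compact torus with Lie algebra $\ft$. A \textbf{Hamiltonian $T$-manifold} $(M,\omega,\phi)$ is a symplectic manifold with an effective $T$-action and an invariant map $\phi\colon M\to\ft^*$ such that $\iota_{X_\zeta}\omega=-d\langle\phi,\zeta\rangle$ for all $\zeta\in\ft$. An \textbf{isomorphism} is an equivariant symplectomorphism that intertwines the moment maps. We call $M$ \textbf{K\"ahler} if it admits an invariant complex structure compatible with $\omega$. It has \textbf{complexity one} if $\dim M=2\dim T+2$. In this paper, a \textbf{complexity one space} is a compact, connected complexity one Hamiltonian $T$-manifold.

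Symplectic toric manifolds are K\"ahler \cite{Delzant}, and so are four-dimensional complexity one spaces \cite{Karshon}. In dimension six this fails \cite{Tolman}. Karshon and Tolman asked in \cite{KT1} which complexity one spaces are K\"ahler. The answer involves their invariants \cite{KT2,KT3}, which we recall in the form given in \cite{CKT}.

Let $M$ be a complexity one space and $\Delta=\phi(M)$. For $\beta\in\Delta$, the reduced space $\phi^{-1}(\beta)/T$ is either a point or a closed oriented surface. Accordingly, we call $\beta$ and the points over it \textbf{short} or \textbf{tall}, and we write $\Delta_\short$, $\Delta_\tall$, and $M_\tall$. The space $M$ is tall if $M=M_\tall$. An orbit is \textbf{exceptional} if all other nearby orbits in its moment fiber have strictly smaller stabilizers. The \textbf{skeleton} $S\subseteq M/T$ is the set of tall exceptional orbits. An \textbf{isomorphism of skeletons} is a homeomorphism that preserves moment values, stabilizers, and symplectic slice representations.

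Let $\bar\phi\colon M/T\to\ft^*$ be induced by $\phi$. There are a closed oriented surface $\Sigma$ and a map $F$, orientation preserving on each reduced space, such that
\begin{equation}\label{eq:triv}
(\bar\phi,F)\colon M_\tall/T\longrightarrow\Delta_\tall\times\Sigma
\end{equation}
is a homeomorphism \cite[Proposition 1.2]{KT3}. The \textbf{genus} of $M$ is that of $\Sigma$. A \textbf{painting} is a continuous map $f\colon S\to\Sigma$ such that $(\bar\phi,f)$ is injective. Two paintings are \textbf{equivalent} if they are homotopic through paintings after one of them is composed with an orientation-preserving homeomorphism of $\Sigma$. The paintings \textbf{associated to $M$} are the restrictions $F|_S$; they are all equivalent. A painting is \textbf{trivial} if it is equivalent to a locally constant one. Our main theorem is the following.

\begin{theorem}\label{thm:main}
A complexity one space $M$ is K\"ahler if and only if the paintings associated to $M$ are trivial.

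Moreover, in this case $\Sigma$ can be given any complex structure, and the K\"ahler structure on $M$ can be chosen so that \eqref{eq:triv} is induced by a holomorphic map $M_\tall\to\Sigma$ that is locally constant on $S$.
\end{theorem}

The ``only if'' direction is the main theorem of Charton, Kessler, and Tolman \cite[Theorem 1.1]{CKT}, and we do not reprove it. The converse is conjectured there, and posed as \cite[Question 1.5]{CKT}.

\begin{remark}
The converse was known in dimension four \cite{Karshon}. For tall, simply connected spaces with two-colorable skeleton, it follows from work in progress of Liu, Palmer, and Tolman announced in \cite{CKT}. As a step towards the general question, Liu \cite[Theorem 1.2]{Liu1} showed that a closed and open subset of the skeleton of a tall space on which $\bar\phi$ is injective is the skeleton of a toric manifold. For tall spaces, this is essentially the existence of a single function $\psi_j$ in Lemma~\ref{lem:global}. Skeletons and toric extensions of certain spaces that are not tall are studied in \cite{Liu2}.
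\end{remark}

We prove Theorem~\ref{thm:main} by building a K\"ahler manifold with the same invariants as $M$. If $M$ is tall, the classification in \cite{KT2} identifies this manifold with $M$. However, that classification excludes many spaces, including all those with isolated fixed points. We therefore prove the general case, which was conjectured by Karshon and Tolman; see \cite[\S1]{CKT}.

\begin{theorem}\label{thm:unique}
Complexity one spaces $M$ and $M'$ are isomorphic if and only if they have the same genus and Duistermaat-Heckman measure, and some isomorphism of skeletons pulls back a painting associated to $M'$ to one equivalent to a painting associated to $M$.
\end{theorem}

The first part of the next corollary removes the tallness assumption from \cite[Corollary 1.3]{CKT}.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Two K\"ahler complexity one spaces are isomorphic exactly if they have the same genus and Duistermaat-Heckman measure, and isomorphic skeletons.
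\item A complexity one space shares these three invariants with a K\"ahler one exactly if $\bar\phi$ is injective on each connected component of its skeleton.
\end{enumerate}
\end{corollary}

\begin{remark}
Our construction follows the algebraic theory of complexity one actions \cite{AH,Timashev}, whose use was proposed in \cite{CKT}. The functions $\psi_j$ form a real version of a divisorial polytope of Ilten and S\"u\ss\ \cite{IS}, and the equations \eqref{eq:V} are modeled on the Cox rings of Hausen and S\"u\ss\ \cite{HS}. The local part of the proof of Theorem~\ref{thm:unique}, which makes maps rigid near exceptional orbits and then works on the quotient, is in the spirit of \cite{KT1,KT2}.
\end{remark}

Section~\ref{sec:prelim} describes local models and collects the results of Karshon and Tolman that we use. In Section~\ref{sec:short}, we show that a complexity one space is determined by its tall part. In Section~\ref{sec:model}, we construct the K\"ahler manifold. Section~\ref{sec:proof} contains the proofs of the results above.

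\section{Complexity one Hamiltonian torus actions}\label{sec:prelim}

In this section, we encode the local models by concave piecewise affine functions. Let $\Lambda=\{v\in\ft\mid\exp(2\pi v)=1\}$. An affine function on $\ft^*$ is \textbf{integral affine} if its linear part lies in $\Lambda$; the constant term is arbitrary. Let $\rho$ be the density of the Duistermaat-Heckman measure, normalized so that the reduced space at a regular value $\beta$ has area $2\pi\rho(\beta)$. For $U\subseteq\ft^*$, write $M_U=\phi^{-1}(U)$ and $U_\tall=U\cap\Delta_\tall$.

Let $p\in M$ have moment value $\alpha$, stabilizer $H$, and slice representation $H\hookrightarrow(S^1)^I$ with weights $\eta_i$, where $|I|=\dim H+1$. A neighborhood of $T\cdot p$ is isomorphic to a neighborhood of the central orbit in the \textbf{local model}
\[
Y=T\times_H(\fh^\circ\times\C^I),\qquad \phi[\tau,\nu,z]=\alpha+\nu+\tfrac12\textstyle\sum_i|z_i|^2\eta_i ,
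\]
and $\Delta$ agrees with $\phi(Y)$ near $\alpha$. There is a non-zero $\xi\in\Z^I$, unique up to sign, such that $H$ is the kernel of $P(z)=\prod z_i^{\xi_i}$ on $(S^1)^I$. The point $p$ is short exactly if $\xi$ has entries of both signs; otherwise we take $\xi\ge0$. It is exceptional exactly if the slice has no trivial summand, that is, if $\sum|\xi_i|\geq2$. If $p$ is short, then $M_U\cong Y_U$ for a neighborhood $U$ of $\alpha$, by properness. For these facts see \cite[\S\S2,4,5]{KT1}.

The torus $G=T\times_H(S^1)^I$ makes $Y$ a toric manifold. Choose a splitting $G\cong T\times S^1$ whose second component is the character $P$. The inclusion $(S^1)^I\to G$ has differential $e_i\mapsto(v_i,\xi_i)$, and these vectors extend to a basis of $\Lambda\oplus\Z$. The $G$-moment map $(\phi,s)$ satisfies
\[
\tfrac12|z_i|^2=L_i(\phi,s):=\ell_i(\phi)+\xi_is,
\]
where $\ell_i$ is affine with linear part $v_i$. It identifies $Y/G$ with the \textbf{cone} $Q=\{L_i\geq0\text{ for all }i\}$. We use three elementary facts.

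\begin{enumerate}
\item[(M1)] The $(v_i,\xi_i)$ are the primitive inward normals to the facets of $Q$. They determine $H$ and the slice representation, since $\tau\mapsto\prod\tau_i^{v_i}$ maps $\ker P$ isomorphically onto $H\subseteq T$. Changing the splitting and the additive constant in $s$ amounts to a \textbf{shear} $s\mapsto s+\lambda(\phi)$, with $\lambda$ integral affine.
\item[(M2)] Let $y\in Y$ and $A=\{i\mid z_i(y)=0\}$. If $\xi|_A=0$, then $y$ is not exceptional. Otherwise, polar coordinates identify $\{z_i\neq0\text{ for all }i\notin A\}$ with an open subset of the local model at $y$, whose cone is $\{L_i\ge0\text{ for all }i\in A\}$. This respects $\omega$, $G$, and $(\phi,s)$, up to the sign convention for $(\xi,s)$.
\item[(M3)] The \textbf{dilation} $\delta_t[\tau,\nu,z]=[\tau,t^2\nu,tz]$, $0\le t\le1$, commutes with $G$ and covers the homothety of $Q$ with ratio $t^2$ about the image of the central orbit. It takes exceptional points to exceptional points.
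\end{enumerate}

\begin{definition}
A \textbf{potential} of a tall orbit $T\cdot p$ is a germ at $\alpha$ of a function on $\Delta$ that differs from $\psi_p=\min_{\xi_i>0}\ell_i/\xi_i$ by an integral affine function.
\end{definition}

Thus $Q=\{\beta\in\phi(Y),\ s\geq-\psi_p(\beta)\}$. By (M1), given $\Delta$ and $\alpha$, a potential carries the same information as the stabilizer and slice representation. It is integral affine exactly if $p$ is not exceptional. By (M2), if $\psi_p$ is integral affine near $\beta$, then $Y$ has no exceptional orbit over $\beta$. Otherwise it has exactly one, given by $s=-\psi_p(\beta)$, and the germ of $\psi_p$ at $\beta$ is a potential of that orbit. By (M3), the skeleton is locally connected. It is closed in $M_\tall/T$.

A \textbf{$\phi$-diffeomorphism} is an orientation-preserving equivariant diffeomorphism that intertwines the moment maps.

\begin{theorem}[Karshon-Tolman]\label{thm:KT}
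Let $M$ and $M'$ be connected complexity one Hamiltonian $T$-manifolds whose moment maps are proper as maps to a convex open set $\mathcal T\subseteq\ft^*$.
\begin{enumerate}
\item If $M$ is tall, then $\rho$ is positive on $\phi(M)$. Near each $\alpha\in\phi(M)$, it differs by an integral affine function from the sum of potentials of the exceptional orbits over $\alpha$ \cite[Definition 1.23 and \S9]{KT3}.
\item If $M$ and $M'$ are tall and satisfy the conditions of Theorem~\ref{thm:unique}, then they are isomorphic \cite[Theorem 1]{KT2}, \cite[Theorem 1.8]{KT3}.
\item Suppose that $H^2(M/T;\Z)=H^2(M'/T;\Z)=0$ and that the Duistermaat-Heckman measures agree. If there is a $\phi$-diffeomorphism $M\to M'$, then $M$ and $M'$ are isomorphic \cite[Proposition 3.3]{KT1}.
\end{enumerate}
\end{theorem}

In \cite{KT3}, part (1) is phrased in terms of the Duistermaat-Heckman function of a truncation $\{s\le c\}$ of the model. This function is $c+\psi_p$.

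Now let $Y$ be the model at a short point, and let $U$ be a convex open neighborhood of $\alpha$. Set $I_\pm=\{i\mid\pm\xi_i>0\}$, $I_0=\{i\mid\xi_i=0\}$, and
\[
\psi^\pm=\min_{i\in I_\pm}\ell_i/|\xi_i|,\qquad Y^\pm=\{z_i\neq0\text{ for all }i\in I_\mp\}.
\]
Let $E^\pm$ be the set of exceptional points in $Y^\pm_U$.

\begin{lemma}\label{lem:short}
\begin{enumerate}
\item $Q=\{\beta\in\phi(Y),\ -\psi^+\le s\le\psi^-\}$ and $\rho=\psi^++\psi^-$. Moreover, $Y_\tall=Y^+\cup Y^-$, and $(\phi,P)$ induces a homeomorphism $Y_\tall/T\to\phi(Y_\tall)\times\CP^1$.
\item There are points $y^\pm\in Y^\pm$ with a common moment value $\beta_*\in U$ such that $Y^\pm$ is an open subset of the local model at $y^\pm$. That model has potential $\psi^\pm$, and its dilations preserve $Y^\pm_U$.
\item $E^\pm$ is non-empty exactly if $\sum_{I_\pm}|\xi_i|\geq2$. In that case it contains $y^\pm$ and is connected, and $\bar\phi$ maps $E^\pm/T$ injectively onto a set that is star-shaped about $\beta_*$.
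\item $P=0$ on $E^+$ and $P=\infty$ on $E^-$. No point of $E^+$ has the same stabilizer as a point of $E^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $Q$ is immediate, and $\rho(\beta)$ is the length of the fiber of $Q$ over $\beta$. Along a fiber of positive length, $|P|^2=\prod(2L_i)^{\xi_i}$ increases strictly from $0$ to $\infty$. So $(\phi,P)$ induces a proper continuous bijection. This proves (1).

Choose $y^\pm$ with $\nu=0$, with $\frac12|z_i|^2=\epsilon|\xi_i|$ for $i\in I_\mp$, and with all other $z_i$ zero. Since $\sum\xi_i\eta_i=0$, these points have the same moment value, and it lies in $U$ for small $\epsilon>0$. By (M2), $Y^\pm_U$ is the preimage of the convex subset $\{\beta\in U,\ L_i>0\text{ for }i\in I_\mp\}$ of the cone of the model at $y^\pm$. This subset contains the image of $y^\pm$, so (2) and (3) follow from (M3).

For a point of $E^+$, the set $A$ of (M2) lies in $I_+\cup I_0$ and $\sum_A\xi_i\ge2$. So $P=0$ there, and the stabilizer $\ker P\cap(S^1)^A$ lies in $(S^1)^{I_+\cup I_0}$ but not in $(S^1)^{I_0}$. Together with the symmetric statement for $E^-$, this proves (4).
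\end{proof}

In particular, a space that is not tall has genus zero. By Theorem~\ref{thm:KT}(1) and Lemma~\ref{lem:short}(1), $\rho$ is continuous and locally concave on $\Delta$, with zero set $\Delta_\short$. Hence, $\Delta_\short$ is a union of closed faces, and $\Delta_\tall=\mathcal T\cap\Delta$ for some intersection $\mathcal T$ of open half-spaces; compare \cite{KT4}.

\begin{lemma}\label{lem:samemodel}
Complexity one spaces with the same Duistermaat-Heckman measure and isomorphic skeletons have the same local model over each short value $\alpha$.
\end{lemma}

\begin{proof}
The spaces have the same $\Delta$, $\rho$, and $\Delta_\short$. Choose a convex neighborhood $U$ of $\alpha$ over which they agree with their models $Y$ and $Y'$. The components of the skeleton over $U$ are the non-empty sets among $E^\pm/T$. So, after possibly changing the sign of $\xi'$, the isomorphism of skeletons takes $E^\pm/T$ to $E'^{\pm}/T$. Near each point of $U_\tall$, the functions $\psi^+$ and $\psi'^+$ are then either potentials of corresponding orbits or both integral affine. Since $U_\tall$ is convex, $\psi^+-\psi'^+$ is integral affine. Because $\psi^++\psi^-=\rho=\psi'^++\psi'^-$, the cones $Q$ and $Q'$ differ by a shear. Now apply (M1).
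\end{proof}

\section{Extending across the short fibers}\label{sec:short}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:extend}
Let $M$ and $M'$ be complexity one spaces with the same Duistermaat-Heckman measure. If $M_\tall$ and $M'_\tall$ are isomorphic, then there is a $\phi$-diffeomorphism $M\to M'$.
\end{proposition}

We will deform the given map until it extends. To pass from local deformations to a global one, we need parameters. A \textbf{family over $U$} is a smooth family of $\phi$-diffeomorphisms $h_b\colon M_U\to M'_U$, where $b$ ranges over a closed manifold $B$. A \textbf{homotopy} is a smooth family $h^t_b$, $t\in[0,1]$, which we may take to be independent of $t$ near $0$ and near $1$. It is \textbf{relative to} a closed set $C\subseteq B$ if it is independent of $t$ for $b$ near $C$. Substituting a smooth function of $\phi$ for a parameter again yields $\phi$-diffeomorphisms, since the same substitution in the inverse family yields their inverses.

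\begin{definition}
An open set $U\subseteq\ft^*$ is \textbf{good} if the following holds for all $B$ and $C$. Every family over $U_\tall$ that extends to a family over $U$ for $b$ near $C$ is homotopic, relative to $C$, to one that extends over $U$ for all $b$.
\end{definition}

Extensions are unique, since $M_\tall$ is dense. Sets disjoint from $\Delta_\short$ are good.

\begin{lemma}\label{lem:union}
If $U_1$, $U_2$, and $U_1\cap U_2$ are good, then so is $U_1\cup U_2$.
\end{lemma}

\begin{proof}
Let $h$ be a family over $(U_1\cup U_2)_\tall$ that extends near $C$. Let $h_1^t$ and $h_2^t$ be homotopies provided by the goodness of $U_1$ and $U_2$. Over $(U_1\cap U_2)_\tall$, define a family parametrized by $B\times\R/4\Z$ by
\[
k_{b,u}=h^{-u}_{1,b}\quad(-1\le u\le0),\qquad k_{b,u}=h^{u}_{2,b}\quad(0\le u\le1),\qquad k_{b,2-u}=k_{b,u}.
\]
It extends over $U_1\cap U_2$ near $(C\times\R/4\Z)\cup(B\times\{\pm1\})$. So there is a homotopy $k^t$, relative to this set, to a family $k^1$ that extends everywhere.

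Choose a smooth $\kappa\colon U_1\cup U_2\to[-1,1]$ equal to $-1$ near $U_1\smallsetminus U_2$ and to $1$ near $U_2\smallsetminus U_1$. Over $U_1\cap U_2$, follow the homotopy $k_{b,t\kappa(\phi)}$ by the homotopy $k^t_{b,\kappa(\phi)}$. Near $U_1\smallsetminus U_2$, this is $h_1^t$ followed by a constant homotopy, and similarly near $U_2\smallsetminus U_1$. We therefore get a homotopy over $(U_1\cup U_2)_\tall$, relative to $C$. Its endpoint extends, because $h_1^1$, $h_2^1$, and $k^1$ do.
\end{proof}

For a model $Y$, let $K$ be the group of maps $[\tau,\nu,z]\mapsto[\tau_0\tau,\nu,kz]$, where $\tau_0\in T$ and $k$ is unitary and commutes with $H$. Two coordinates carry the same character of $H$ only if $\xi=e_i-e_j$. In that case $K=G\cdot U(2)$, and otherwise $K=G$.

\begin{lemma}\label{lem:rescale}
Let $Y$ be the model at an exceptional point, tall or short. Let $h$ be a $\phi$-diffeomorphism between invariant neighborhoods of the central orbit. There is a smooth path of orientation-preserving, $\phi$-preserving, equivariant open embeddings from $h$ to an element of $K$, defined on
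\[
\{y\mid\delta_ty\text{ lies in the domain of }h\text{ for all }t\in[0,1]\}.
\]
The path depends smoothly on parameters, and it is constant if $h\in K$.
\end{lemma}

\begin{proof}
The map $h$ preserves the coordinate $\nu$ and the $H$-fixed set $\{z=0\}$. In local trivializations of $Y\to T/H$, write $h(u,\nu,z)=(u'(u,\nu,z),\nu,z'(u,\nu,z))$. Then
\[
\delta_t^{-1}h\delta_t(u,\nu,z)=\big(u'(u,t^2\nu,tz),\ \nu,\ t^{-1}z'(u,t^2\nu,tz)\big).
\]
Since $z'(u,\nu,0)=0$, this extends smoothly to $t=0$. By equivariance, the limit has the form $[\tau,\nu,z]\mapsto[\tau_0\tau,\nu,kz]$. Here $k$ is real linear, commutes with $H$, and preserves the orientation and $\sum|z_i|^2\eta_i$.

The relations among the characters of $H$ on $\C^I$ are generated by $\xi$. By Schur's lemma, the group of such $k$ is therefore a product of circles with at most one other factor. That factor is $U(2)$ if $\xi=e_i-e_j$; $U(1,1)$ if $\xi=e_i+e_j$; $GL^+_2(\R)$ if $\xi=2e_i$; and $\C^\times$ if $\xi=ne_i$ with $n\geq3$. In each case, polar decomposition retracts the group onto its unitary subgroup, compatibly with multiplication by $H$. We follow the rescaling by this retraction.
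\end{proof}

We also need a standard consequence of Smale's theorem. Let $Z_0$ be a subset of $\{0,\infty\}\subset\CP^1$. Let $\mathcal D$ be the group of orientation-preserving diffeomorphisms of $\CP^1$ that agree with some rotation $w\mapsto e^{i\theta}w$ near each point of $Z_0$. Let $\mathcal K\subset\mathcal D$ be $SO(3)$ if $Z_0=\emptyset$, and $SO(2)$ otherwise. For families in $\mathcal D$, the neighborhoods of $Z_0$ are to be independent of the parameter.

\begin{lemma}\label{lem:smale}
A smooth family in $\mathcal D$ that lies in $\mathcal K$ near $C$ is smoothly homotopic in $\mathcal D$, relative to $C$, to a family in $\mathcal K$.
\end{lemma}

\begin{proof}
Continuous homotopies can be smoothed, so it suffices to find a continuous one. For $Z_0=\emptyset$, this is Smale's theorem \cite{Smale}. Otherwise, say $0\in Z_0$. After composing with a family of rotations, we may assume that the maps are the identity near $0$.

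If $Z_0=\{0\}$, we use that the group of compactly supported diffeomorphisms of the plane is contractible \cite{Smale}. If $Z_0=\{0,\infty\}$, let $\theta(b)\in\R$ be the total change of argument along the image of the positive real axis. Compose with the twists $w\mapsto e^{-it\theta(b)\kappa(|w|)}w$, where $\kappa$ is $0$ near $0$ and $1$ near $\infty$. At $t=1$ the family lies in the identity component of the group of compactly supported diffeomorphisms of $\C^\times$, which is contractible \cite{ES}.
\end{proof}

In the next two lemmas, $M=M'=Y$ is the model at a short point, and $U$ is a convex open neighborhood of its moment value $\alpha$. We use the notation of Lemma~\ref{lem:short}.

\begin{lemma}\label{lem:rigid}
A family $h$ over $U_\tall$ that lies in $K$ near $C$ is homotopic, relative to $C$, to a family in $K$.
\end{lemma}

\begin{proof}
Each $h_b$ preserves stabilizers, moment values, and the exceptional set. By Lemma~\ref{lem:short}(3) and (4), it takes each orbit in $E^+\cup E^-$ to itself. All the homotopies below are constant for $b$ near $C$.

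\emph{Step 1: we make $h$ rigid near $E^\pm$.} Suppose that $E^+\neq\emptyset$, so that $K=G$. View $Y^+$ inside the model at $y^+$, and apply Lemma~\ref{lem:rescale} in that model. Its dilations preserve $E^+$. So we obtain a path $h^t_b$ from $h^0_b=h_b$ to some $\gamma^+(b)\in G$, defined near $B\times[0,1]\times E^+$. These maps take each orbit in $E^+$ to itself, so near $E^+$ they take values in $Y^+_U$.

The vector field $\Theta^t_b=(dh^t_b)^{-1}\partial_th^t_b$ is invariant and annihilates $\phi$. Multiply it by an invariant cut-off function that equals $1$ near $B\times[0,1]\times E^+$ and vanishes near $E^-$. Let $f^t_b$ be the flow of the negative of the product; it exists because the moment fibers are compact. Near $E^+$ we have $h_b^t\circ f^t_b=h_b$. Hence, $h_b\circ(f_b^t)^{-1}$ is a homotopy whose endpoint equals $\gamma^+(b)$ near $B\times E^+$. Treating $E^-$ in the same way, we may assume that $h_b=\gamma^\pm(b)\in G$ near $B\times E^\pm$.

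\emph{Step 2: we make $h$ induce rotations.} By Lemma~\ref{lem:short}(1), $h_b$ induces homeomorphisms $\bar h_{b,\beta}$ of $\CP^1$, for $\beta\in U_\tall$. Near $E^\pm/T$, they are rotations that depend only on $b$.

Near a non-exceptional orbit, $Y$ is a product $Y'\times\C$, where $Y'$ is a toric $T$-model and $\phi$ factors through $Y'$. We may take $P$ or $1/P$ as the coordinate on $\C$. Indeed, if $P\neq0,\infty$, then $(s,\arg P)$ are coordinates on the reduced space and $\partial_s\log|P|>0$. Otherwise, $P^{\pm1}$ is a unit times a single coordinate $z_i$, which spans the trivial summand of the slice. In these charts, smooth invariant functions are smooth functions of $(\phi,P^{\pm1})$ \cite{Schwarz}. Therefore, $\bar h_{b,\beta}$ is a smooth family of orientation-preserving diffeomorphisms.

First deform this family through $\bar h_{b,\,\beta+t(\beta_*-\beta)}$, $0\le t\le1$. Since $\phi(E^\pm)$ is star-shaped about $\beta_*$, the rotations near $E^\pm/T$ are unchanged. The resulting family is independent of $\beta$. It lies in $\mathcal D$, where $Z_0=P(E^+\cup E^-)$. Now apply Lemma~\ref{lem:smale} to deform it into $\mathcal K$.

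This deformation is generated by a vector field tangent to the factor $\CP^1$. Near $E^\pm/T$, the field is $c^\pm(b,t)\,\partial_\theta$, which lifts to a multiple of the generator of $S^1\subset G$. Elsewhere, it lifts in the product charts. An invariant partition of unity gives an invariant lift that annihilates $\phi$. Composing with its flow as in Step~1, we may assume that $h_b$ induces an element $\bar h_b\in\mathcal K$ independent of $\beta$.

\emph{Step 3: we deform $h$ along the orbits.} By Lemma~\ref{lem:short}(3), $Z_0$ is empty exactly if $\xi=e_i-e_j$. So in all cases $K/T\cong\mathcal K$. Fix $y_0\in Y_{U_\tall}$ with trivial stabilizer. There is a unique $k_b\in K$ that induces $\bar h_b$ and takes $y_0$ to $h_b(y_0)$, and it is smooth in $b$.

By a theorem of Haefliger and Salem \cite{HaS} (see \cite[\S4]{KT1}), an equivariant diffeomorphism that takes each $T$-orbit to itself is multiplication by a smooth invariant $T$-valued function. Hence, $k_b^{-1}h_b(y)=\lambda(b,y)\cdot y$ for such a function $\lambda$ on $B\times Y_{U_\tall}$, with $\lambda(b,y_0)=1$. Since $U_\tall\times\CP^1$ is simply connected, $\lambda=\exp\chi$ for a unique smooth invariant $\chi$ with $\chi(b,y_0)=0$. The maps $y\mapsto k_b\big(\exp((1-t)\chi(b,y))\cdot y\big)$ complete the homotopy.
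\end{proof}

\begin{lemma}\label{lem:localgood}
The set $U$ is good.
\end{lemma}

\begin{proof}
Let $h$ be a family over $U_\tall$ that extends over $U$ for $b$ in an open set $O\supseteq C$. Choose a closed neighborhood $C'\subseteq O$ of $C$. The dilations of $Y$ preserve $Y_U$, so for $b\in O$ Lemma~\ref{lem:rescale} deforms $h_b$ into $K$ through $\phi$-diffeomorphisms of $Y_U$. Multiply the time parameter by a function of $b$ that is supported in $O$ and equals $1$ near $C'$. Then apply Lemma~\ref{lem:rigid}, relative to $C'$.

This gives a homotopy $h^t$ from $h$ to a family in $K$, such that $h^t_b$ extends over $U$ for all $t$ and all $b\in\operatorname{int}C'$. Choose $\kappa\colon B\to[0,1]$ equal to $0$ near $C$ and to $1$ near $B\smallsetminus\operatorname{int}C'$. Then $h_b^{t\kappa(b)}$ is relative to $C$, and its endpoint extends for all $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
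By Lemma~\ref{lem:samemodel}, we can cover $\Delta_\short$ by finitely many open sets $O_n$ such that both $M$ and $M'$ are isomorphic over $O_n$ to one short model $Y_n$.

Given a finite set $\mathcal H$ of affine hyperplanes and $\alpha\in\ft^*$, remove from $\ft^*$ the hyperplanes in $\mathcal H$ that do not contain $\alpha$. Let $U(\alpha)$ be the component of $\alpha$ in what remains. There are finitely many such sets, and they are convex. If $U(\alpha)$ meets $U(\alpha')$, then their intersection is $U(\frac12(\alpha+\alpha'))$.

Choose $\mathcal H$ so that every face of $\Delta$, and the moment image of every set $\{z_i=0\}\subset Y_n$, is an intersection of closed half-spaces bounded by members of $\mathcal H$. If $U(\alpha)$ meets one of these polyhedra, then $\alpha$ lies in it. Add enough hyperplanes that $U(\alpha)$ lies in some $O_n$ whenever $\alpha\in\Delta_\short$.

We claim that each $U=U(\alpha)$ is good. We may assume that $U$ meets $\Delta_\short$. Then $\alpha\in\Delta_\short$ and $U\subseteq O_n$ for some $n$. The coordinates $z_i$ of $Y_n$ that do not vanish over $\alpha$ vanish nowhere over $U$. So, by (M2), $(Y_n)_U$ is an open subset of $Y_U$, where $Y$ is the model over $\alpha$. The corresponding subset of the convex set $Q\cap(U\times\R)$ is open and closed, so $(Y_n)_U=Y_U$. The claim now follows from Lemma~\ref{lem:localgood}.

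By Lemma~\ref{lem:union} and induction on the number of sets, every union of the sets $U(\alpha)$ is good. In particular, $\ft^*$ is good. Take $B$ to be a point and $C=\emptyset$.
\end{proof}

\section{The K\"ahler model}\label{sec:model}

In this section, $M$ is a complexity one space of genus $g$ such that $\bar\phi$ is injective on each component of the skeleton $S$. We prove the following.

\begin{proposition}\label{prop:model}
Let $\Sigma$ be a compact Riemann surface of genus $g$. There is a K\"ahler complexity one space $X$ with the same genus and Duistermaat-Heckman measure as $M$, and with an isomorphic skeleton. It carries an invariant holomorphic map $\pi\colon X_\tall\to\Sigma$ that induces a homeomorphism $X_\tall/T\to\Delta_\tall\times\Sigma$ and is locally constant on the skeleton.
\end{proposition}

By local connectedness and Lemma~\ref{lem:short}(3), each point of $\Delta$ has a neighborhood that meets the images of only finitely many components of $S$. So we can write $S=S_1\sqcup\dots\sqcup S_m$, where $m\geq2$ and each $S_j$ is a component or is empty.

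\begin{lemma}\label{lem:global}
There are concave piecewise affine functions $\psi_1,\dots,\psi_m$ on $\Delta$, with rational slopes and with $\sum\psi_j=\rho$, that have the following properties.
\begin{enumerate}
\item Let $\beta\in\Delta_\tall$. If $S_j$ has an orbit over $\beta$, then the germ of $\psi_j$ is a potential of that orbit. Otherwise, $\psi_j$ is integral affine near $\beta$.
\item Let $\beta\in\Delta_\short$. There are $j\neq k$ such that $\psi_l$ is integral affine near $\beta$ for all $l\ne j,k$. Over a neighborhood of $\beta$, the subset $\{-\psi_j\le s\le\sum_{l\neq j}\psi_l\}$ of $\Delta\times\R$ is a shear of the cone of the model over $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$. Condition (1) prescribes a germ at each $\beta\in\Delta_\tall$, up to integral affine functions. A representative of this germ also satisfies (1) at all nearby points. Indeed, $S_j$ is open in $S$, and $\bar\phi\colon S_j\to\Delta_\tall$ is proper and injective. So near $\beta$, the set $S_j$ is either empty or consists of the exceptional orbits of a single local model. The differences of these representatives form a cocycle with values in the constant sheaf $\Lambda\oplus\R$. Since $\Delta_\tall$ is convex, we can adjust them so that they glue to a function $\psi_j$ on $\Delta_\tall$. By Theorem~\ref{thm:KT}(1), $\rho-\sum\psi_j$ is integral affine; add it to $\psi_1$.

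Let $\beta$ be short, and identify $M$ with the model over a convex neighborhood $U$ of $\beta$. The sets $E^\pm/T$ are connected. If both are non-empty, then both meet the fiber over $\beta_*$, so they lie in different components of $S$. Hence, we can choose $j\neq k$ with $E^+/T\subseteq S_j$ and $E^-/T\subseteq S_k$. The functions $\psi_j-\psi^+$, $\psi_k-\psi^-$, and $\psi_l$ for $l\neq j,k$ are then integral affine on $U_\tall$. So all the functions extend over $U\cap\Delta$, and (2) follows from $\sum\psi_l=\rho=\psi^++\psi^-$. Finally, each $\psi_j$ is locally concave and locally piecewise affine, and $\Delta$ is compact and convex.
\end{proof}

Let $J_j$ index the affine functions that agree with $\psi_j$ on some non-empty open set. Write them as $\ell_i/\xi_i$, where $\xi_i\geq1$, $\ell_i$ has linear part $v_i$, and $(v_i,\xi_i)\in\Lambda\oplus\Z$ is primitive. Extend $\psi_j$ to $\ft^*$ as $\min_{J_j}\ell_i/\xi_i$. Let $J_0$ index the facets of $\Delta$ that are not contained in $\Delta_\short$. Write their inequalities as $\ell_i\geq0$, with primitive linear parts $v_i$, and set $\xi_i=0$. Let $J=J_0\sqcup\dots\sqcup J_m$. Then
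\begin{equation}\label{eq:Delta}
\Delta=\big\{\beta\in\ft^*\ \big|\ \ell_i(\beta)\geq0\text{ for all }i\in J_0,\ \textstyle\sum_j\psi_j(\beta)\geq0\big\}.
\end{equation}
Indeed, along a segment from the interior of $\Delta$ that leaves through a short facet, the concave function $\sum\psi_j$ becomes negative. Since $\Delta$ is bounded, the $v_i$ span $\ft$.

For $\beta\in\Delta$ and $1\le j\le m$, set
\[
A_j(\beta)=\{i\in J_0\cup J_j\mid\ell_i(\beta)=\xi_i\psi_j(\beta)\}.
\]
If $\beta$ is tall, then by Lemma~\ref{lem:global}(1) the vectors $(v_i,\xi_i)$, $i\in A_j(\beta)$, are the facet normals of the cone of a local model. This is the model of the orbit in $S_j$ over $\beta$ if there is one, and that of a non-exceptional orbit otherwise. In particular, these vectors extend to a basis of $\Lambda\oplus\Z$.

Next, we define an auxiliary K\"ahler manifold $W$. Normalize $d^c$ by $d^c\log|z|=d\arg z$. Fix distinct points $p_1,\dots,p_m\in\Sigma$ and an area form $\omega_\Sigma$ of area $2\pi$, which we take to be the Fubini-Study form if $g=0$. Give the line bundle $\mathcal O(-p_j)$ a Hermitian metric such that the function $u_j=\log|w_j|$ on its non-zero vectors satisfies $dd^cu_j=\omega_\Sigma$. The section of $\mathcal O(p_j)$ that vanishes at $p_j$ is a fiberwise linear holomorphic function $\sigma_j$ on $\mathcal O(-p_j)$. Let $\|\sigma_j\|(x)$ be its norm over $x\in\Sigma$.

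Let $\pi\colon W^\circ\to\Sigma$ be the bundle of tuples $(w_1,\dots,w_m)$ of non-zero vectors over a common point. Set
\[
\Psi=\tfrac14e^{2u_1}+\tfrac12\sum_{j\geq2}(u_j-u_1)^2,\qquad r_j=\frac{\partial\Psi}{\partial u_j},\qquad R=\sum_jr_j=\tfrac12e^{2u_1}.
\]
Since $\Psi$ is strictly convex in $u$ and $R>0$, the form
\[
\omega_W=d\Big(\sum_jr_j\,d^cu_j\Big)=\sum_{j,k}\frac{\partial^2\Psi}{\partial u_j\partial u_k}\,du_j\wedge d^cu_k+R\,\pi^*\omega_\Sigma
\]
is K\"ahler. The natural $(S^1)^m$-action has moment map $r$, and $(r,\pi)$ identifies $W^\circ/(S^1)^m$ with $\{R>0\}\times\Sigma$. Putting $\epsilon_1=0$ and $\epsilon_j=1$ for $j\geq2$, we have
\begin{equation}\label{eq:norm}
|\sigma_j(w)|^2=2R\,e^{2\epsilon_jr_j}\,\|\sigma_j\|^2(\pi(w)).
\end{equation}

If $g>0$, let $W=W^\circ$. If $g=0$, identify each $\mathcal O(-p_j)$ with the tautological bundle with its standard metric, and write $w_j=t_jw_1$ with $t_1=1$. Then $W^\circ$ is the open subset $\{w_1\neq0\}$ of
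\[
W=\C^2\times(\C^\times)^{m-1}.
\]
The form $\omega_W$ extends to a flat K\"ahler form on $W$. The action and the functions $r_j$ and $\sigma_j$ extend as well, with $R=\frac12|w_1|^2$ and $\sigma_j=t_j\lambda_j(w_1)$ for pairwise independent linear forms $\lambda_j$. In both cases, $r$ is proper as a map to its image.

Let $P_j(z)=\prod_{i\in J_j}z_i^{\xi_i}$ for $1\le j\le m$. The torus $\hat T=(S^1)^J$ acts on $\C^J$, and it acts on $W$ through $(P_1,\dots,P_m)\colon\hat T\to(S^1)^m$. It preserves
\begin{equation}\label{eq:V}
V=\{(z,w)\in\C^J\times W\mid P_j(z)=\sigma_j(w)\text{ for }1\le j\le m\}.
\end{equation}
Its moment map has components $\mu_i=\frac12|z_i|^2+\xi_ir_j$ for $i\in J_j$, where the second term is absent if $j=0$. Let $N$ be the kernel of the surjection $\hat T\to T$, $\tau\mapsto\prod\tau_i^{v_i}$. The set
\[
Z=\{(z,w)\in V\mid\text{there is }\beta\in\ft^*\text{ with }\mu_i(z,w)=\ell_i(\beta)\text{ for all }i\in J\}
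\]
is a level set of the $N$-moment map on $V$. Define $X=Z/N$, and let $\phi\colon X\to\ft^*$ be given by $\beta$.

\begin{lemma}\label{lem:fibers}
The space $X$ is compact and connected, and $\phi(X)=\Delta$. Each fiber over $\Delta_\short$ is one orbit, and $(\phi,\pi)$ induces a homeomorphism $X_{\Delta_\tall}/T\to\Delta_\tall\times\Sigma$. Over $(\beta,p_j)$ the vanishing coordinates $z_i$ are those with $i\in A_j(\beta)$. Over any other point $(\beta,x)$ they are those with $i\in J_0$ and $\ell_i(\beta)=0$.
\end{lemma}

\begin{proof}
A point of $Z$ over $\beta$ satisfies $\ell_i(\beta)\geq0$ for $i\in J_0$, $r_j\leq\psi_j(\beta)$ for all $j$, and $R\geq0$. So $\beta\in\Delta$ by \eqref{eq:Delta}.

Fix $(\beta,x)\in\Delta\times\Sigma$. By \eqref{eq:norm}, the absolute values of the equations \eqref{eq:V} read
\[
\prod_{i\in J_j}\big(2\ell_i(\beta)-2\xi_ir_j\big)^{\xi_i}=2R\,e^{2\epsilon_jr_j}\,\|\sigma_j\|^2(x).
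\]
Regard $R\geq0$ as a parameter. On $(-\infty,\psi_j(\beta)]$, the left side decreases strictly in $r_j$ from $\infty$ to $0$, and the right side is non-decreasing. So there is a unique solution $r_j(R)$. It is continuous and non-increasing in $R$, and it equals $\psi_j(\beta)$ exactly if $R\|\sigma_j\|(x)=0$. Therefore, the equation $\sum r_j(R)=R$ has a unique solution $R\in[0,\rho(\beta)]$, which is positive exactly if $\beta$ is tall. This determines $r$ and all the $|z_i|$, and it shows which $z_i$ vanish. If $R=0$, then $g=0$, $w_1=0$, and $x$ plays no role.

Choosing $z_i\geq0$ and $\sigma_j(w)\geq0$ gives a point of $Z$ with these data. Any two such points have the form $(z,w)$ and $(\tau z,cw)$, with $\tau\in\hat T$ and $c\in(S^1)^m$. If $\sigma_j(w)\neq0$, then $c_j=P_j(\tau)$. Otherwise $z_i=0$ for some $i\in J_j$, and we can change $\tau_i$ so that $c_j=P_j(\tau)$. So the two points lie in one $\hat T$-orbit.

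The solution $r$ is unique and bounded, so it is continuous on the compact set $\Delta\times\Sigma$. It takes values in $r(W)$. By properness of $r$, the set $Z$ is compact. The remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:smooth}
The variety $V$ is smooth along $Z$, and $N$ acts freely on $Z$.
\end{lemma}

\begin{proof}
Fix $(z,w)\in Z$ over $\beta$, and let $A=\{i\mid z_i=0\}$. The $P_l$ involve disjoint sets of variables. So the equations \eqref{eq:V} have independent differentials provided that the $d\sigma_l$ are independent for those $l$ with $dP_l=0$. For such $l$ we have $\sigma_l(w)=P_l(z)=0$.

Suppose that $\beta$ is tall. Then at most one $\sigma_l$ vanishes at $w$, and it has non-zero differential. Moreover, $A\subseteq A_j(\beta)$ for some $j$, and the stabilizer of $(z,w)$ in $\hat T$ is $\{\tau\in(S^1)^A\mid P_j(\tau)=1\}$. The vectors $(v_i,\xi_i)$, $i\in A$, extend to a basis. Hence, $\tau\mapsto(\prod\tau_i^{v_i},P_j(\tau))$ is injective on $(S^1)^A$, and the stabilizer meets $N$ trivially.

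Suppose that $\beta$ is short. Then $w_1=0$ and $A=\bigcup_lA_l(\beta)$. Choose $j$ and $k$ as in Lemma~\ref{lem:global}(2). For $l\neq0,j,k$, the set $A\cap J_l$ has one element $i_l$, and $\xi_{i_l}=1$; thus $dP_l\neq0$. Since $d\sigma_j$ and $d\sigma_k$ are independent, $V$ is smooth at $(z,w)$.

The stabilizer now consists of the $\tau\in(S^1)^A$ with $P_1(\tau)=\dots=P_m(\tau)$. For such $\tau$ we have $\tau_{i_l}=P_k(\tau)$. Put $v=\sum_{l\ne0,j,k}v_{i_l}$. If $\tau$ also lies in $N$, then its components in $A\cap(J_0\cup J_j\cup J_k)$ lie in the kernel of the homomorphism to $T\times S^1$ defined by the vectors
\[
(v_i,\xi_i)\quad\big(i\in A\cap(J_0\cup J_j)\big),\qquad(v_i+\xi_iv,\,-\xi_i)\quad(i\in A\cap J_k).
\]
These are the primitive normals to distinct facets of $\{-\psi_j\le s\le\sum_{l\neq j}\psi_l\}\subset\Delta\times\R$ through its point over $\beta$. By Lemma~\ref{lem:global}(2), they extend to a basis. So $\tau=1$.
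\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
By Lemma~\ref{lem:smooth}, $X$ is a K\"ahler reduction by a free action, of complex dimension $|J|+1-\dim N=\dim T+1$. The torus $T=\hat T/N$ acts holomorphically with moment map $\phi$. It acts freely over $(\beta,x)$ if $\beta$ is interior and $x\neq p_1,\dots,p_m$. By Lemma~\ref{lem:fibers}, $X$ is a complexity one space of genus $g$ with $X_\tall=X_{\Delta_\tall}$. The map $\pi$ is holomorphic and invariant on $W^\circ$, so it descends to a holomorphic map on $X_\tall$.

We next find the skeleton. Consider a point over $(\beta,x)\in\Delta_\tall\times\Sigma$, with $A$ as above. Its stabilizer in $\hat T$ maps isomorphically onto its stabilizer $H\subseteq T$. As a representation of $H$, the tangent space of $\C^J\times W$ is the sum of $\C^A$ and a trivial representation. Passing to $V$, to $X$, and to the slice removes only trivial summands, and the slice has complex dimension $\dim H+1$.

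If $x\neq p_1,\dots,p_m$, then $\dim H=|A|$, so the slice has a trivial summand and the point is not exceptional. If $x=p_j$, then $A=A_j(\beta)$, $H\cong\ker P_j\cap(S^1)^A$, and the slice is $\C^A$. By (M1), the point is then exceptional exactly if $S_j$ has an orbit over $\beta$, and in that case the stabilizers and slice representations agree. Thus, the skeleton of $X$ is $\bigsqcup_j\bar\phi(S_j)\times\{p_j\}$. It is isomorphic to $S$, because $\bar\phi\colon S_j\to\Delta_\tall$ is a proper injection.

Finally, we compute the area of the reduced space at a regular value $\beta$ in the interior of $\Delta$. Parametrize it over $\Sigma\smallsetminus\{p_1,\dots,p_m\}$ by the section on which all the $z_i$ are real and positive. The form on $\C^J$ pulls back to zero. Since $\sigma_j(w)>0$ and $u_j=\log|\sigma_j|-\log\|\sigma_j\|$, the form $d^cu_j$ pulls back to $\theta_j=-d^c\log\|\sigma_j\|$. In a coordinate $x$ centered at $p_j$, this is $-d\arg x$ plus a smooth form, and $\theta_j$ is smooth elsewhere. The $r_j$ are continuous on $\Sigma$, with $r_j(p_j)=\psi_j(\beta)$. By Stokes' theorem, the area is
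\[
\int d\Big(\sum_jr_j\theta_j\Big)=2\pi\sum_j\psi_j(\beta)=2\pi\rho(\beta).
\]
Hence, $X$ and $M$ have the same Duistermaat-Heckman measure.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:unique}}\label{sec:proof}

We first prove the classification theorem, and then combine it with Proposition~\ref{prop:model}.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
An isomorphism clearly preserves the invariants. Conversely, assume that they agree. Then $M$ and $M'$ have the same $\Delta$ and $\Delta_\tall$. Since $\Delta_\tall=\mathcal T\cap\Delta$ for a convex open set $\mathcal T$, Theorem~\ref{thm:KT}(2) shows that $M_\tall\cong M'_\tall$. If $\Delta_\short=\emptyset$, we are done.

Otherwise, the genus is zero, and Proposition~\ref{prop:extend} gives a $\phi$-diffeomorphism $M\to M'$. By \eqref{eq:triv} and compactness, $M/T$ is obtained from $\Delta\times S^2$ by collapsing each sphere over $\Delta_\short$ to a point; see also \cite{KT4}. As $\Delta$ is contractible, $M/T$ is homotopy equivalent to the join $\Delta_\short*S^2$. This is the triple suspension of a non-empty complex, so $H^2(M/T;\Z)=0$. The same holds for $M'$. By Theorem~\ref{thm:KT}(3), $M$ and $M'$ are isomorphic.
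\end{proof}

\begin{lemma}\label{lem:trivial}
If a skeleton admits a trivial painting, then $\bar\phi$ is injective on each of its components, and any two trivial paintings with values in $\Sigma$ are equivalent.
\end{lemma}

\begin{proof}
The first claim holds because $(\bar\phi,f)$ is injective for a locally constant painting $f$. The skeleton has finitely many components. Moving the values of $f$ slightly keeps distinct values distinct, so it is a homotopy through paintings. We may therefore assume that different components have different values. The orientation-preserving homeomorphisms of $\Sigma$ act transitively on tuples of distinct points, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M$ is K\"ahler, then its paintings are trivial by \cite[Theorem 1.1]{CKT}.

Conversely, assume that they are trivial, and fix a complex structure on $\Sigma$. By Lemma~\ref{lem:trivial}, Proposition~\ref{prop:model} applies and yields a K\"ahler space $X$. The holomorphic map $\pi$ preserves the orientations of the reduced spaces, so it restricts to a locally constant painting associated to $X$. By Lemma~\ref{lem:trivial}, the pull-back of this painting to $S$ is equivalent to the paintings associated to $M$. Theorem~\ref{thm:unique} now gives an isomorphism $M\to X$. Pull back the complex structure and $\pi$.
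\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
K\"ahler spaces have trivial paintings, so (1) follows from Lemma~\ref{lem:trivial} and Theorem~\ref{thm:unique}. In (2), the condition is necessary by Lemma~\ref{lem:trivial} and sufficient by Proposition~\ref{prop:model}.
\end{proof}

\end{document}
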